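\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}{Notation}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\sS}{\mathscr S}
\newcommand{\zz}{\mathsf z}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1:} {\sl #2}\par\smallskip\noindent\ignorespaces}

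\title{\bf Multi--frequency averaging through separatrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent\footnotesize
We justify the averaging method across separatrices for smooth perturbations, of size $\e$, of
integrable systems with an arbitrary number of frequencies. For non--degenerate frequencies and
transversal crossings the error over times $1/\e$, in the mean over initial data, is $O(\sqrt\e)$.
If each separatrix is approached from a single domain, the probabilities of capture are given by
the flux formula up to $O(\sqrt\e)$. Both estimates are optimal.

\medskip\noindent
MSC2020 numbers: 34C29, 37J35, 37J40, 70H11, 70K65\\
Key words: Averaging method. Separatrix crossing. Resonances. Probability of capture.
Action--angle variables.
\end{abstract}

\section{Introduction}

In 1963 V.~I.~Arnol'd \cite{A63} considered a particle moving in a double well with a friction of
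size $\e$. The basins of the two wells wind around each other in strips of width of order $\e$, and
he proposed to describe the outcome by a probability of capture\footnote{Probabilities of this kind
appear also in \cite{LSN} and \cite{GP}; compare \cite[\S~6.1.10]{AKN} for general information.}.
The recipe in use ever since is to follow the averaged system up to the separatrix, to choose one of
the adjacent domains with probability proportional to the flux of phase volume into it, and to resume
averaging there. Here we justify this recipe for perturbations of integrable systems with
{\sl any} number of frequencies, and we determine its accuracy.

Averaging meets two obstructions, resonances and separatrices, and each is well understood in the
absence of the other. Away from separatrices the error tends to zero in measure (Anosov \cite{An},
Kasuga \cite{Ka}), and for non--degenerate frequencies its mean over initial data is $O(\sqrt\e)$
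(Neishtadt \cite{N76}); see also \cite{Ba}, \cite{DGL} and \cite[\S~6.1.9]{AKN}. With one frequency
there are no resonances. In that case the accuracy across a separatrix is $O(\e|\log\e|)$ for most
initial data and the flux formula holds; see Neishtadt \cite{N17} and, for oscillators with friction,
Brin and Freidlin \cite{BF}.

With two or more frequencies both obstructions are present, and resonances accumulate on the
separatrix. The two--frequency case was treated by Neishtadt and Okunev \cite{NO}. For analytic
systems, under genericity conditions on the perturbation and a monotonicity condition on the frequency
along averaged solutions, they prove the flux formula and the accuracy $O(\sqrt\e|\log\e|)$ outside a
set of measure $O(\sqrt\e|\log\e|^5)$. Two frequencies allow one to follow a trajectory through the
resonances one at a time. With three or more the resonant surfaces intersect each other, and we know
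of no estimate of the accuracy and no proof of the flux formula. This case includes the pendulum with
quasi--periodic forcing, and perturbations of integrable Hamiltonian systems with three or more
degrees of freedom.

Our results are Theorem~\ref{accuracy} and Theorem~\ref{capture}.\\
Theorem~\ref{accuracy} says that the mean error is still $O(\sqrt\e)$, with no logarithmic loss, after
any finite number of transversal crossings.\\
Theorem~\ref{capture} says that, if each separatrix is approached from a single domain, the slow
motion converges in law, at the rate $\sqrt\e$, to the Markov process prescribed by the recipe. These
rates are new also for two frequencies. Convergence without a rate requires only that resonant tori
have measure zero.\\
In \S~\ref{nondeg} we verify the non--degeneracy hypothesis under conditions of Kolmogorov type, for
Diophantine forcing, and for almost every translate of arbitrary frequencies. For analytic systems we
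obtain a power rate under R\"ussmann's condition. An example shows that the rate $\sqrt\e$ cannot be
improved in either theorem. Tangential crossings and degenerate saddles are not considered.

The proofs never follow a trajectory through a resonance. We solve the homological equation
approximately in $L^1$, cutting off the small divisors at the level $\sqrt{\e/|h|}$, where $h$ is the
energy measured from the separatrix. The layer $|h|\sim\eta$ then contributes
$\sqrt\e\,\eta^{1/4}$ up to powers of $\log\eta$, and the sum over dyadic layers converges.
Appendix~\ref{appA} deals with period integrals near a separatrix, and Appendix~\ref{appB} with two
elementary facts.

Several ingredients are known. Approximate solution of the homological equation in the mean goes back
to \cite{Ka} and \cite{N76}; for the link with transport equations see \cite{Go}. The derivation of
probabilities from a balance of phase volume is classical \cite{AKN}, \cite{N17}. So are the
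logarithmic expansions of Proposition~\ref{logs}; for their analytic form, in the case of the action,
see Biasco and Chierchia \cite[Theorem~3.1]{BC}.

\section{Integrable systems in standard form}\label{standard}

Consider the system
\begin{equation}\label{system}
\dot q=\partial_pH+\e f_q\,,\qquad \dot p=-\partial_qH+\e f_p\,,\qquad
\dot z=\e f_z\,,\qquad \dot\lambda=\Omega+\e f_\lambda\,.
\end{equation}
Here $(p,q)$ are Darboux coordinates on a surface $\Sigma$, $z\in\R^m$, $\lambda\in\T^n$ and
$m,n\ge0$. The functions $H$ and $\Omega$ depend on $(p,q,z)$, the vector field $f$ depends on all the
variables, and all data are $C^\infty$. The unperturbed vector field $X$ has $n+1$ frequencies and
preserves the volume $\mu=dp\,dq\,dz\,d\lambda$ (measures on tori are normalized). We need this form
only near each level curve of $H$.

\begin{definition}\label{defstandard}
Let $M$ be a manifold with a smooth volume $\mu$ and a vector field $X$, and let $\pi:M\to\cB$ be a
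proper continuous map onto a locally compact metrizable space. The system is in {\bf standard form} if
every $b\in\cB$ has an open neighborhood $U$ (a {\bf chart} centred at $b$) such that:
\begin{itemize}
\item $\pi^{-1}(U)=\mathcal N\times\T^n$, with $\mathcal N$ open in $\Sigma\times Z$ and $Z\subset\R^m$
an open cube, and $X$, $\mu$ are as above;
\item $(H,z):\mathcal N\to(-h_0,h_0)\times Z$ is proper and onto, with $h_0\le1/e$, and the fibres of
$\pi$ (the {\bf leaves}) are the products of $\T^n$ with the connected components of the fibres of
$(H,z)$;
\item $H=0$ on $\pi^{-1}(b)$, and the level $\{H(\cdot,z)=0\}$ is connected for every $z$;
\item either $H(\cdot,z)$ has no critical points ({\bf regular} chart), or its critical points are
finitely many non--degenerate saddles, which depend smoothly on $z$ and lie on $\{H=0\}$
({\bf hyperbolic} chart).
\end{itemize}
\end{definition}

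We shrink charts freely, and always so that the data extend smoothly to their closures. The value of
$H$ is denoted by $h$. A hyperbolic chart is an open book\footnote{Compare \cite{FW}.}: the {\sl wall}
$\{h=0\}$ is the common boundary of finitely many {\sl pages}, on each of which $(h,z)$ are
coordinates. A regular chart counts as a single page with no wall. Points off the walls are called
regular. Functions on $\cB$ are identified with functions on $M$ which are constant on leaves.

\begin{remark}
(i) The figure eight and the separatrices of the pendulum give charts with three pages. The
normalization $H=0$ is obtained by subtracting from $H$ a function of $z$.

\noindent
(ii) The case $n=0$ is that of \cite{N17}, the case $n=1$, $\Omega=1$ is that of \cite{NO}, and a
constant $\Omega$ describes quasi--periodic forcing. An integrable Hamiltonian $H(p,q,I)$ corresponds
to $z=I$, $\Omega=\partial_IH$. Up to a finite covering, this is the form of a Liouville integrable
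system near a topologically stable non--degenerate hyperbolic leaf of corank one \cite{Zu}.
\end{remark}

On a page let $T(h,z)$ be the period of the motion of $(p,q)$. For a function $G$ on $M$ let
$\langle G\rangle$ be its mean in $\lambda$, and set
\[
\bar G:=\frac1T\oint\langle G\rangle\,dt\,,\qquad
\bar\mu:=\pi_*\mu=T\,dh\,dz\,,\qquad
\omega:=\Big(\frac{2\pi}T,\,\bar\Omega\Big)\in\R^{n+1}\,.
\]
Thus $\bar G$ is the conditional expectation of $G$ given $\pi$, and $\omega$ is the frequency vector.

\begin{definition}
Let $\ell:=\big|\log|h|\big|$. A smooth function $\sigma(h,z)$ on a page of a hyperbolic chart is a
{\bf symbol}, $\sigma\in\sS$, if for all $j$ and $\beta$ there is $C$ such that
$|(h\partial_h)^j\partial_z^\beta\sigma|\le C\ell^C$.
\end{definition}

Symbols form an algebra, which contains $1/\sigma$ whenever $\sigma\in\sS$ is bounded away from zero.
If $\sigma\in\sS$, then $\partial_h(h\sigma)\in\sS$ and
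$\int_0^h\sigma\,dh'=h\int_0^1\sigma(hv,z)\,dv\in h\sS$. The following proposition is proved in
Appendix~\ref{appA}.

\begin{proposition}\label{logs}
Let $G(p,q,z)$ be smooth. On each page of a hyperbolic chart
\begin{equation}\label{expansion}
\oint G\,dt=-a_G(z)\log|h|+b_G(z)+h\,\sigma_G(h,z)\,,\qquad\sigma_G\in\sS\,,
\end{equation}
with $a_G$, $b_G$ smooth. The function $a_G$ is a linear combination, with positive coefficients
independent of $G$, of the values of $G$ at the saddles adjacent to the page. If these values vanish,
$b_G$ is the integral of $G\,dt$ along the separatrices bounding the page.\\
If $H$, $G$ and the area form are real analytic, then $\oint G\,dt=A_G(h,z)\log|h|+B_G(h,z)$, with
$A_G$ and $B_G$ real analytic near $h=0$.
\end{proposition}

In particular $T$ is comparable to $\ell$, and averages of smooth functions, as well as $\omega$, are
bounded symbols.

Let now $f$ be a smooth vector field on $M$ with compact support, and let $f_h$ be the derivative of
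$H$ along $f$. In the slow time $s=\e t$ the {\sl averaged system} is
\begin{equation}\label{averaged}
\frac{dh}{ds}=\bar f_h\,,\qquad\frac{dz}{ds}=\bar f_z\,.
\end{equation}
It defines a vector field $\bar f$ on the regular set, independently of the chart. An {\sl averaged
trajectory} is a continuous path $y_s$ in $\cB$ which meets the walls at finitely many times and solves
\eqref{averaged} at all other times.

Since $H=0$ at the saddles for every $z$, the full differential of $H$ vanishes there, and so does
$f_h$. Hence we can define the {\sl flux} into the $j$--th page,
\begin{equation}\label{flux}
\Theta_j(z):=\pm\lim_{h\to0}T\bar f_h=\pm\, b_{\langle f_h\rangle}(z)\,,
\end{equation}
where $\pm$ is the sign of $h$ on the page. Each separatrix has $H>0$ on one side and $H<0$ on the
other, so that $\sum_j\Theta_j=0$. The page is {\sl incoming} if $\Theta_j<0$ and {\sl outgoing} if
$\Theta_j>0$.

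We measure distances in $\cB$ with the line element $T|dh|+|dz|$. It is equivalent to $|dI|+|dz|$,
where $I$ is the action of the motion of $(p,q)$, and it dominates $|dh|+|dz|$. More precisely, we patch
these line elements by a partition of unity\footnote{The line elements of two charts are locally
equivalent. Indeed, on a page the change of variables $(h,z)\mapsto(h',z')$ is smooth up to the wall,
as one sees by restricting it to a transversal section, and $\partial_zh'=O(h)$.}, and denote by $d$ the
resulting length metric, truncated at $1$.

\begin{definition}\label{defnondeg}
A chart is {\bf non--resonant} if on each page the set $\{k\cdot\omega=0\}$ has measure zero for every
$k\in\Z^{n+1}\setminus\{0\}$. A hyperbolic chart is {\bf $\alpha$--non--degenerate}, $0<\alpha\le1$, if
there are $C,\nu$ such that on each page, for all such $k$, all $\delta>0$ and all $0<\eta\le h_0$,
\begin{equation}\label{ND}
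\meas\big\{(h,z):\ \eta/2\le|h|<\eta\,,\ \ |k\cdot\omega|<\delta\big\}
\le C|k|^\nu\eta^{3/4}\delta^\alpha\,.
\end{equation}
For a regular chart one drops the restriction on $h$ and the factor $\eta^{3/4}$.
\end{definition}

These properties pass to smaller charts and do not involve $f$. The typical value is $\alpha=1$; see
Proposition~\ref{criteria}.

\section{Accuracy of the averaging method}

Fix a compact set $K$ of regular points and a time $S>0$. Let $\cK$ be the closure of the set of points
reached in time at most $S$ by averaged trajectories issuing from $K$. It is compact, since $f$ has
compact support.

\begin{assumption}\label{ass1}
At every wall point of $\cK$ all the fluxes are different from zero, and $\cK$ is covered by
non--resonant charts.
\end{assumption}

Let $\phi^s$ be the flow of $V:=\e^{-1}X+f$, that is, the perturbed flow in the slow time. For
$x\in\pi^{-1}(K)$ define the slow motion and the error of averaging by
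\[
b^\e_s(x):=\pi(\phi^sx)\,,\qquad
e_\e(x):=\inf_y\ \sup_{0\le s\le S}d\big(b^\e_s(x),y_s\big)\,,
\]
where $y$ runs over the averaged trajectories with $y_0=\pi(x)$.

\begin{theorem}\label{accuracy}
Under Assumption~\ref{ass1}, $\int_{\pi^{-1}(K)}e_\e\,d\mu\to0$ as $\e\to0$. If $\cK$ is covered by
$\alpha$--non--degenerate charts, there is $C$ such that
\begin{equation}\label{main1}
\int_{\pi^{-1}(K)}e_\e\,d\mu\le C\e^{\alpha/2}\,,\qquad0<\e\le1\,.
\end{equation}
\end{theorem}

\begin{remark}\label{rem1}
(i) For $\alpha=1$ the initial data with $e_\e>r$ have measure $O(\sqrt\e/r)$. The hypotheses of
\cite{NO} imply $\alpha=1$, by Proposition~\ref{criteria}--(iii). Thus in their setting the mean error,
and the measure of the data with an error of order one, are $O(\sqrt\e)$ rather than
$O(\sqrt\e|\log\e|^5)$. On the other hand, their uniform bound outside the exceptional set does not
follow from \eqref{main1}.

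\noindent
(ii) Compactness of the support of $f$ is no restriction as long as $\cK$ is compact. One may cut $f$
off outside a neighborhood of $\pi^{-1}(\cK)$, and trajectories with small $e_\e$ do not see the
cut--off.
\end{remark}

\begin{notation}
We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $\e$, of the point and of the Fourier
index, and $a\asymp b$ if $a\lesssim b\lesssim a$. The exponent in $\ell^C$ may change from line to line.
By $\cR$ we denote any function of $\e$ which tends to zero and which, in the
$\alpha$--non--degenerate case, is $\lesssim\e^{\alpha/2}$. The gradient on $M$ is $\nabla$ and the norm
of $L^1(\mu)$ is $\|\cdot\|_1$.\\
Estimates are written for hyperbolic charts. In regular charts they hold with $h$ and $\ell$ replaced
by $1$ in all weights, and with `symbol' meaning `smooth function'. If a function depends on
$s\in[0,S]$, then $s$ counts as one more component of $z$ in the definition of its regularity.
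\end{notation}

Since $\Div V=\Div f$ is bounded, the Jacobian of $\phi^s$ is bounded above and below, and
\begin{equation}\label{jac}
\|G\circ\phi^s\|_1\lesssim\|G\|_1\,,\qquad|s|\le S\,.
\end{equation}
Let $\cW$ be the class of continuous, compactly supported functions on $M$ (or on $[0,S]\times M$) which
are locally Lipschitz off the singular leaves, with gradient bounded by a power of $\ell$. Such
functions may be differentiated across separatrices, by the following lemma, proved in
Appendix~\ref{appB}.

\begin{lemma}\label{sobolev}
Every function in $\cW$ is a limit, uniformly and in $W^{1,1}$, of smooth compactly supported functions.
If $G\in\cW$ does not depend on $s$, then for almost every $x$ one has
$G(\phi^sx)-G(x)=\int_0^s(VG)(\phi^{s'}x)\,ds'$ for all $s\in[0,S]$.
\end{lemma}

\noindent{\bf Proof of Theorem~\ref{accuracy}.} There are four steps.

\step{1}{Angle variables near a wall}

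\begin{lemma}\label{angles}
Over each page there are angles $\vartheta\in\T^{n+1}$ such that $X=\omega\cdot\partial_\vartheta$,
$\mu=\bar\mu\otimes d\vartheta$ and $|\nabla\vartheta|\lesssim\ell^C/|h|$. If $g$ is a finite sum
\begin{equation}\label{class}
g=\sum_i\sigma_iG_i\,,\qquad\sigma_i\in\sS\,,\quad G_i\ \text{smooth on the whole of }\pi^{-1}(U)\,,
\end{equation}
then for every $N$ there is $C_N$ such that its Fourier coefficients satisfy
\begin{equation}\label{fourier}
|g_k|+|h\partial_hg_k|+|\partial_zg_k|\le C_N\,\ell^{C_N}|k|^{-N}\,,\qquad k\ne0\,.
\end{equation}
\end{lemma}

\begin{proof}
We use the boxes $|v_1|,|v_2|\le r_0$ of Appendix~\ref{appA}, in which $H=v_1v_2$ and
$|dt|=\gamma\,|dv_1/v_1|$ with $\gamma>0$ smooth. Let $t\in[0,T)$ be the time elapsed since the last
passage through a fixed transversal section, lying on a side of a box, and set
\[
\vartheta=(\vartheta_0,\hat\vartheta)\,,\qquad\vartheta_0:=\frac{2\pi t}T\,,\qquad
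\hat\vartheta:=\lambda-\psi\,,\qquad\psi:=\int_0^t(\Omega-\bar\Omega)\,dt'\,.
\]
Since $\psi$ is $T$--periodic in $t$ and $dp\,dq=dh\,dt$, these are angles in which $X$ and $\mu$ have the
stated form.

In a box, say in the quadrant $v_1,v_2>0$, take $(\xi,h,z)$ as coordinates, with $\xi=\log v_1$. Up to
a sum of passage times, which are symbols, $t$ is the integral of
$\pm\gamma(e^{\xi'},he^{-\xi'},z)\,d\xi'$ from $\log r_0$, or from $\log(h/r_0)$, to $\xi$. This interval
has length $O(\ell)$. Hence $|\partial_\xi t|\asymp1$, and the derivatives $\partial_\xi$, $h\partial_h$,
$\partial_z$ of $t$, and likewise of $\psi$, are $O(\ell^C)$. Outside the boxes the same is true with
$\xi$ any smooth coordinate along the level curves. In a box $|\nabla\xi|\lesssim1/v_1\lesssim1/|h|$, and
the bound on $\nabla\vartheta$ follows.

By implicit differentiation at fixed $\vartheta$, the derivatives $h\partial_h$ and $\partial_z$ of $\xi$
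and $\lambda$ are $O(\ell^C)$; hence so are those of $v_1=e^\xi$ and $v_2=he^{-\xi}$. Therefore
$|g|+|h\partial_hg|+|\partial_zg|\lesssim\ell^C$, at fixed $\vartheta$, for every $g$ of the form
\eqref{class}. This class is preserved by $\partial_{\hat\vartheta}=\partial_\lambda$ and by
$\partial_{\vartheta_0}=\frac T{2\pi}(X-\bar\Omega\cdot\partial_\lambda)$. Integration by parts in
$\vartheta$ gives \eqref{fourier}.
\end{proof}

\step{2}{The homological equation}

\begin{lemma}\label{homological}
Let $g$, possibly depending on $s$, be supported over a compact subset of one of the charts covering
$\cK$. Suppose that on each page $g$ has the form \eqref{class} and $\bar g=0$. Then for $0<\e\le1$
there is $u\in\cW$, supported over the same set, such that, uniformly in $s$,
\begin{equation}\label{corrector}
\e|u|+\e|\partial_su|\lesssim\sqrt\e\,,\qquad\|Xu-g\|_1+\e\|\nabla u\|_1\le\cR\,.
\end{equation}
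\end{lemma}

\begin{proof}
On each page set $\delta:=\sqrt{\e/|h|}$ and
\[
m_k:=\frac{-{\rm i}\,k\cdot\omega}{(k\cdot\omega)^2+\delta^2}\,,\qquad
D_k:=\frac{\delta^2}{(k\cdot\omega)^2+\delta^2}\le1\,,\qquad
u:=\sum_{k\ne0}g_km_ke^{{\rm i}k\cdot\vartheta}\,.
\]
Then $g-Xu=\sum g_kD_ke^{{\rm i}k\cdot\vartheta}$. From $|m_k|\le1/(2\delta)$ and \eqref{fourier} we get
$|u|+|\partial_su|\lesssim\ell^C\sqrt{|h|/\e}$. This gives the first estimate, and shows that $u$ extends
continuously by zero to the singular leaves.

Next, $|\omega|\lesssim1$, $|\nabla\omega|\lesssim\ell^C/|h|$, $|\nabla\delta^2|\lesssim\delta^2/|h|$ and
$((k\cdot\omega)^2+\delta^2)^{-1}=|h|D_k/\e$. Hence
\[
|m_k|\lesssim|k|\,|h|\,D_k/\e\,,\qquad|\nabla m_k|\lesssim|k|\,\ell^CD_k/\e\,.
\]
The factor $|h|$ in the first bound compensates the factor $1/|h|$ in the bounds for $\nabla g_k$ and
$\nabla\vartheta$. Thus, for any fixed $N$,
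\begin{equation}\label{pointwise}
|Xu-g|+\e|\nabla u|\lesssim\ell^C\sum_{k\ne0}|k|^{-N}D_k\,.
\end{equation}
In particular $u\in\cW$. In a non--resonant chart $D_k\to0$ almost everywhere as $\e\to0$, and the
integral of \eqref{pointwise} tends to zero by dominated convergence.

Assume now \eqref{ND}. On the layer $\eta/2\le|h|<\eta$ we have $\delta\asymp\delta_\eta:=\sqrt{\e/\eta}$,
and $D_k\lesssim4^{-i}$ wherever $|k\cdot\omega|\ge2^i\delta_\eta$. Therefore
\[
\int_{\eta/2\le|h|<\eta}D_k\,dh\,dz\lesssim
\sum_{i\ge0}4^{-i}|k|^\nu\eta^{3/4}(2^{i+1}\delta_\eta)^\alpha
\lesssim|k|^\nu\eta^{1/4}\e^{\alpha/2}\,.
\]
Take $N>\nu+n+1$ and recall that $d\bar\mu\lesssim\ell\,dh\,dz$. Summing over $k$ and over
$\eta=2^{-j}h_0$, we find that the integral of \eqref{pointwise} is
$\lesssim\e^{\alpha/2}\sum_{j\ge0}(1+j)^C2^{-j/4}\lesssim\e^{\alpha/2}$.
\end{proof}

Call a function $\Phi$ on a hyperbolic chart {\sl tame} if
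\[
\Phi=\Phi_0(z)+h\,\sigma_j(h,z)\quad\text{on the $j$--th page}\,,\qquad\sigma_j\in\sS\,,
\]
where $\Phi_0$, the value on the wall, is smooth and does not depend on $j$. On a regular chart tame
means smooth. Smooth functions of tame functions are tame, and tame functions with compact support
belong to $\cW$. For $\Phi$ tame, with compact support in one of our charts, define
\[
\cE_\Phi(x):=\sup_{0\le s\le S}\Big|\Phi(b^\e_s)-\Phi(b^\e_0)-\int_0^s(\bar f\Phi)(b^\e_{s'})\,ds'\Big|\,.
\]
The function $g:=f\Phi-\bar f\Phi=(f_h-\bar f_h)\partial_h\Phi+(f_z-\bar f_z)\cdot\partial_z\Phi$
satisfies the hypotheses of Lemma~\ref{homological}. With the corresponding $u$ we have
$V(\Phi-\e u)=\bar f\Phi+g-Xu-\e fu$. By Lemma~\ref{sobolev}, for almost every $x$,
\[
\cE_\Phi(x)\le2\e\sup|u|+\int_0^S|g-Xu-\e fu|(\phi^sx)\,ds\,.
\]
Hence, by \eqref{jac} and \eqref{corrector},
\begin{equation}\label{EPhi}
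\int_{\pi^{-1}(K)}\cE_\Phi\,d\mu\le\cR\,.
\end{equation}

\step{3}{Straightening the averaged system}
The averaged field is not Lipschitz at a wall. However, it becomes constant in tame coordinates.

\begin{lemma}\label{straight}
In a small chart centred at a wall point where no flux vanishes there is a tame map
$\kappa=(\tau,\zeta)$, with values in $\R\times\R^m$, such that:

\noindent{\rm(i)} $\kappa=(0,z)$ on the wall, $\tau<0$ on incoming pages, $\tau>0$ on outgoing pages, and
$\bar f\kappa=(1,0)$;

\noindent{\rm(ii)} on the $j$--th page $(\tau,\zeta)$ are coordinates and $\bar\mu=w_j\,d\tau\,d\zeta$, with
$w_j-|\Theta_j(z)|\in h\sS$;

\noindent{\rm(iii)} for any two points $b$, $b'$ of the chart
\begin{equation}\label{metric}
d(b,b')\asymp
\begin{cases}
|\tau-\tau'|+|\zeta-\zeta'|&\text{if they lie in the closure of one page,}\\
|\tau|+|\tau'|+|\zeta-\zeta'|&\text{otherwise.}
\end{cases}
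\end{equation}
\end{lemma}

\begin{proof}
On the $j$--th page let $F_h:=T\bar f_h$ and $F_z:=T\bar f_z$. By Proposition~\ref{logs},
$F_h\in\pm\Theta_j+h\sS$. Thus $|F_h|\asymp1$, and $F_z/F_h$, $T/F_h$ are symbols of size $O(\ell)$. Taking
$h$ as independent variable in \eqref{averaged}, consider
\[
\zz(h,\zeta)=\zeta+\int_0^h\frac{F_z}{F_h}\big(h',\zz(h',\zeta)\big)\,dh'\,,\qquad
\tau(h,\zeta):=\int_0^h\frac T{F_h}\big(h',\zz(h',\zeta)\big)\,dh'\,.
\]
The function $F_z/F_h$ and all its $z$--derivatives are bounded by powers of $\ell$, which are integrable.
Hence the first equation has a unique solution and, by Gronwall's inequality, its $\zeta$--derivatives of
every order are bounded. By the equation and induction on the number of derivatives $h\partial_h$, $\zz$
is a symbol in $(h,\zeta)$. Then so are both integrands, so that $\zz-\zeta$ and $\tau$ belong to $h\sS$.

In particular $\partial_\zeta\zz\to{\rm Id}$ as $h\to0$, and we can solve $z=\zz(h,\zeta)$ for $\zeta$.
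Implicit differentiation shows that $\zeta(h,z)$ is a symbol. Therefore $\zeta-z$ and $\tau$ belong to
$h\sS$ also as functions of $(h,z)$. This proves that $\kappa$ is tame, and (i) holds by construction.

Contract $w_j\,d\tau\wedge d\zeta=\pm T\,dh\wedge dz$ with $\bar f$ and restrict to $h={\rm const}$. One
finds $w_j=|F_h|/\det\partial_z\zeta$, which gives (ii). Finally, as $h\to0$,
\[
d\tau=(T/F_h)\,dh+o(1)\,d\zeta\,,\qquad dz=O(\ell)\,dh+({\rm Id}+o(1))\,d\zeta\,.
\]
Hence $|d\tau|+|d\zeta|\asymp T|dh|+|dz|$, and (iii) follows in a smaller chart.
\end{proof}

\step{4}{Construction of the averaged trajectory}
Cover $\cK$ by finitely many small charts $U_i$ with maps $\kappa_i$, given by Lemma~\ref{straight} in
hyperbolic charts and equal to $(h,z)$ in regular ones. In each chart $\bar f\kappa=W(\kappa)$ for a
Lipschitz vector field $W$, and the averaged trajectories are exactly the continuous paths along which
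$d\kappa/ds=W(\kappa)$. It follows that those issuing from $K$ extend to $[0,S]$ and form a compact set
of paths. (In particular $e_\e$ is lower semicontinuous, hence measurable.)

Choose smooth cut--off functions $\chi_i(h,z)$, with compact support in $U_i$, such that the interiors
$U_i'$ of the sets $\{\chi_i=1\}$ cover $\cK$. Let $\cE:=\sum_i\cE_{\chi_i\kappa_i}$. By \eqref{EPhi} it is
enough to prove that
\begin{equation}\label{shadow}
e_\e(x)\lesssim\cE(x)\qquad\text{for almost every }x\in\pi^{-1}(K)\,.
\end{equation}
Since $d\le1$, we may assume that $\cE=\cE(x)$ is small. By Fubini's theorem we may also assume that
$b_s:=b^\e_s(x)$ is regular for almost every $s$.

The variables $h$ and $z$ have bounded speed along slow motions and along averaged trajectories. Hence
there are $r>0$ and a subdivision $0=s_0<\dots<s_L=S$, independent of $\e$, with the following property.
For every $b\in\cK$ there is $i$ such that any slow motion or averaged trajectory which is $r$--close to
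$b$ at some time in $[s_j,s_{j+1}]$ stays in $U_i'$ during this whole interval.

We construct by induction an averaged trajectory $y$ on $[0,s_j]$, with $y_0=b_0$ and
$d(b_s,y_s)\le C_j\cE$. Given such a $y$, extend it to $[s_j,s_{j+1}]$ in any way. On this interval $b_s$
and $y_s$ lie in one set $U_i'$, and
\[
\Big|\kappa(b_s)-\kappa(b_{s_j})-\int_{s_j}^sW(\kappa(b_{s'}))\,ds'\Big|\le2\cE\,.
\]
By Gronwall's inequality $|\kappa(b_s)-\kappa(y_s)|\lesssim\cE$. In a regular chart this completes the
inductive step.

In a hyperbolic chart it remains to match the pages. Note that $\kappa(y_s)$ does not depend on the
extension, and that $\tau_s:=\tau(y_s)=\tau_{s_j}+s-s_j$. Let $C'$ be a large constant. As long as
$|\tau_s|\le C'\cE$, \eqref{metric} gives $d(b_s,y_s)\lesssim\cE$ whatever the pages are. On each of the
intervals
\[
I_\pm:=\{s\in[s_j,s_{j+1}]:\ \pm\tau_s>C'\cE\}
\]
the number $\tau(b_s)$ has the sign of $\tau_s$, so that $b_s$ stays on one page. It suffices that $y_s$ be
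on that same page.

If the interval contains $s_j$, this follows from \eqref{metric} and $d(b_{s_j},y_{s_j})\le C_j\cE$,
provided $C'$ is large. This covers $I_-$, which is empty or contains $s_j$. If $I_+$ is not empty and does
not contain $s_j$, then $y$ crosses the wall at the time $s_*=s_j-\tau_{s_j}\ge s_j-C'\cE$. Here $s_*>0$,
because $K$ is at a positive distance from the walls and $\cE$ is small. At time $s_*$ we let $y$ enter
the outgoing page occupied by $b_s$ for $s\in I_+$. If $s_*<s_j$ this changes the part of $y$ already
constructed, but only by $O(\cE)$. The induction is complete, and with it the proof of \eqref{shadow} and
of Theorem~\ref{accuracy}. \qed

\section{Probabilities of capture}

We now determine how the initial data are distributed among the averaged trajectories.

\begin{assumption}\label{ass2}
At every wall point of $\cK$ exactly one page is incoming.
\end{assumption}

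This holds, for instance, for motion with friction in a potential with several wells. Give the incoming
page the label $0$ and, for the outgoing pages, set
\begin{equation}\label{prob}
P_j(z):=\frac{\Theta_j(z)}{|\Theta_0(z)|}\,,\qquad\text{so that}\quad\sum_{j\ne0}P_j=1\,.
\end{equation}
Let $\rho$ be a smooth probability density on $M$ supported in $\pi^{-1}(K)$. Let $Y_s$, $0\le s\le S$, be
the Markov process on $\cB$ with initial law $\bar\rho\,\bar\mu$ which follows the averaged system and, on
reaching a wall at the point $z$, enters the $j$--th page with probability $P_j(z)$, independently of the
past.

\begin{theorem}\label{capture}
Under Assumptions~\ref{ass1} and~\ref{ass2} the following three quantities tend to zero with $\e$. If
$\cK$ is covered by $\alpha$--non--degenerate charts, they are $O(\e^{\alpha/2})$.

\smallskip\noindent{\rm(i)} {\bf(Law of the slow motion)} The supremum of
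\[
\Big|\int_M\Psi\big(b^\e(x)\big)\rho(x)\,d\mu-\mathbb E\,\Psi(Y)\Big|
\]
over all functions $\Psi:C([0,S],\cB)\to[-1,1]$ which are $1$--Lipschitz for the uniform distance.

\smallskip\noindent{\rm(ii)} {\bf(Capture)} The difference
\[
\Big|\int_{\{b^\e_S\in\mathcal D\}}\rho\,d\mu-\mathbb P(Y_S\in\mathcal D)\Big|\,,
\]
where $\mathcal D$ is a connected component of the regular set, provided no averaged trajectory issuing
from $K$ is on a wall at time $S$.

\smallskip\noindent{\rm(iii)} {\bf(Phase density)} The total variation of
$\phi^S_*(\bar\rho\,\mu)-\varrho_S\,\mu$, where $\varrho_s$ is the density of $Y_s$ with respect to
$\bar\mu$.
\end{theorem}

\begin{remark}
(i) Suppose that the trajectories cross a figure eight once, at the point $z_*(x)$. Then (ii) says that
the probability of capture into the $j$--th loop is $\int P_j(z_*)\rho\,d\mu+O(\e^{\alpha/2})$. By
approximation in $L^1$ the convergence, without a rate, holds also for the uniform density on a small
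ball. Letting the ball shrink to a point $x$, we obtain $P_j(z_*(x))$ as the probability in the sense of
\cite{A63}.

\noindent
(ii) For a slowly varying integrable Hamiltonian $H(p,q,I,\e t)$ the flux into a loop is the rate of
growth of its area at fixed $I$.

\noindent
(iii) Statement (i) includes the asymptotic independence of consecutive crossings. Without
Assumption~\ref{ass2}, Theorem~\ref{accuracy} still applies, but we make no claim on probabilities:
independence can fail already for one frequency, compare \cite[\S~2.4, Remark~7]{N17}.
\end{remark}

\noindent{\bf Proof of Theorem~\ref{capture}.} We keep the charts, the number $r$ and the subdivision of
Step~4 above.

\step{1}{An averaged trajectory is determined by its end point}
We claim that any two averaged trajectories issuing from $K$ satisfy
\begin{equation}\label{backward}
d(y_{s'},y'_{s'})\lesssim d(y_s,y'_s)\,,\qquad0\le s'\le s\le S\,.
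\end{equation}
It is enough to take $s'$ and $s$ in one interval of the subdivision and to assume $d(y_s,y'_s)<r$, so that
both paths lie in one chart. If the chart is regular, use Gronwall's inequality. If it is hyperbolic,
$\kappa(y)-\kappa(y')$ is constant. As there is only one incoming page, the right--hand side of
\eqref{metric} at time $s'$ equals $|\tau-\tau'|+|\zeta-\zeta'|$, unless the paths lie on two different
outgoing pages. In that case they remain there, and $|\tau|+|\tau'|$ increases. This proves
\eqref{backward}.

\step{2}{The density of the process is tame}
The set of pairs $(s,y_s)$ with $y_0\in K$ is compact, and the law of $Y_s$ vanishes near any $(s,b)$
outside it. By \eqref{backward}, the law near $(s,y_s)$ is obtained by transporting $\bar\rho\,\bar\mu$
along the trajectories close to $y$. Follow $y$ from time $0$. Between crossings the transport is by a
smooth flow, which preserves smoothness of the density in $(s,b)$.

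Suppose that the density is smooth near $y$ just before a crossing. In the coordinates of
Lemma~\ref{straight} the flow is a translation. Hence near the crossing the law of $Y_s$ is
$Q(\tau-s,\zeta)\,d\tau\,d\zeta$ on the incoming page, with $Q$ smooth, and
$P_j(\zeta)Q(\tau-s,\zeta)\,d\tau\,d\zeta$ on the $j$--th outgoing page. With $P_0:=1$,
Lemma~\ref{straight} and \eqref{prob} give, on every page,
\begin{equation}\label{gluing}
\varrho_s=\frac{P_j(\zeta)\,Q(\tau-s,\zeta)}{w_j}=\frac{Q(-s,z)}{|\Theta_0(z)|}+h\,\sigma_j\,,
\qquad\sigma_j\in\sS\,.
\end{equation}
The first term does not depend on $j$; this is the only place where the value of $P_j$ is used. Thus
$\varrho$ is tame near the crossing and smooth after it. Since $y$ has finitely many crossings, $\varrho$
is tame in each of our charts. It is supported in $\cK$ and belongs to $\cW$.

\step{3}{The Liouville equation}
Let $g:=\partial_s\varrho+\Div(\varrho f)$. On each page $g$ has the form \eqref{class}. For a smooth
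function $\Phi$ with compact support in a page,
\[
\int\Phi\,g\,d\mu=\frac d{ds}\int\Phi\,\varrho_s\,d\bar\mu-\int(\bar f\Phi)\,\varrho_s\,d\bar\mu=0\,,
\]
so that $\bar g=0$. The functions $\chi_i\prod_{j<i}(1-\chi_j)$ are smooth on $M$, are constant on leaves,
and add up to $1$ near $\cK$. Splitting $g$ by means of them, we obtain from Lemma~\ref{homological} a
function $u\in\cW$ satisfying \eqref{corrector}. Since $X\varrho=0$ and $\Div X=0$, the function
$\tilde\varrho:=\varrho-\e u$ satisfies
\[
\partial_s\tilde\varrho+\Div(\tilde\varrho\,V)=g-Xu-\e\,\partial_su-\e\Div(uf)=:\Delta_s\,,
\qquad\|\Delta_s\|_1\le\cR\,.
\]
For smooth $\tilde\varrho$, and hence by Lemma~\ref{sobolev} for $\tilde\varrho\in\cW$, Duhamel's formula
reads
\[
\tilde\varrho_S\,\mu-\phi^S_*(\tilde\varrho_0\,\mu)=\int_0^S\phi_*^{S-s}(\Delta_s\,\mu)\,ds\,.
\]
Push--forward preserves total variation, $\e|u|\lesssim\sqrt\e$ and $\varrho_0=\bar\rho$. This proves (iii).

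\step{4}{Conclusion}
Let $\Gamma$ be a function on $\cB$, supported in a fixed compact neighborhood of $\cK$, with supremum and
Lipschitz constant $\lesssim1$. Then $\Gamma\in\cW$, $X\Gamma=0$ and $\|f\Gamma\|_1\lesssim1$. Apply
Lemma~\ref{homological} to $\rho-\bar\rho$, with the same partition of unity, and call $u_0$ the resulting
function. Then $\|\rho-\bar\rho-\e\Div(u_0V)\|_1\le\cR$. Since $V$ commutes with its own flow,
\[
\Big|\e\int\Div(u_0V)\,\Gamma\circ\phi^S\,d\mu\Big|
=\Big|\e\int u_0\,(f\Gamma)\circ\phi^S\,d\mu\Big|\lesssim\sqrt\e\,,
\]
by \eqref{jac} and \eqref{corrector}. Together with (iii) this gives, uniformly in $\Gamma$,
\begin{equation}\label{final}
\Big|\int\Gamma(b^\e_S)\,\rho\,d\mu-\mathbb E\,\Gamma(Y_S)\Big|\le\cR\,.
\end{equation}

Let $K_S$ be the compact set of the end points $y_S$ with $y_0\in K$. Given $\Psi$ as in (i), set
$\Gamma(y_S):=\Psi(y)$. By \eqref{backward} this defines a Lipschitz function on $K_S$, and we extend it to
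a function $\Gamma$ as above. Then $\Psi(Y)=\Gamma(Y_S)$ and, for every averaged trajectory $y$ with
$y_0=\pi(x)$,
\[
|\Psi(b^\e)-\Gamma(b^\e_S)|\le|\Psi(b^\e)-\Psi(y)|+|\Gamma(y_S)-\Gamma(b^\e_S)|
\lesssim\sup_sd(b^\e_s,y_s)\,.
\]
The left--hand side is therefore $\lesssim e_\e(x)$, and (i) follows from \eqref{final} and
Theorem~\ref{accuracy}.

In case (ii), $K_S$ consists of regular points. Hence we can choose $\Gamma$ equal to the indicator
function of $\mathcal D$ on the $c$--neighborhood of $K_S$, for some $c>0$. The two functions can differ
at $b^\e_S(x)$ only if $e_\e(x)\ge c$. By Theorem~\ref{accuracy} this happens on a set of measure at most
$\cR$, and (ii) follows from \eqref{final}. \qed

\section{Non--degeneracy and optimality}\label{nondeg}

In this section we give sufficient conditions for \eqref{ND} and show that the rate $\sqrt\e$ is optimal.
On a page of a hyperbolic chart let $\Omega_*(z):=\lim_{h\to0}\bar\Omega=a_\Omega/a_1$, in the notation of
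\eqref{expansion}. If there is a single saddle, $\Omega_*$ is the value of $\Omega$ there.

\begin{proposition}\label{criteria}
Consider a sufficiently small chart centred at $b$.

\noindent{\rm(i)} For Lebesgue almost every $\Omega_0\in\R^n$, the chart is $1$--non--degenerate when
$\Omega$ is replaced by $\Omega+\Omega_0$.

\noindent{\rm(ii)} It is $1$--non--degenerate if $b$ is regular and the matrix
$(\omega,\partial_h\omega,\partial_z\omega)$ has rank $n+1$ at $b$; or if $b$ is on a wall and, for each
page, $(\Omega_*,\partial_z\Omega_*)$ has rank $n$ at $b$.

\noindent{\rm(iii)} Let $\Omega$ be constant, with $|\hat k\cdot\Omega|\ge c|\hat k|^{-\nu_0}$ for all
$\hat k\in\Z^n\setminus\{0\}$. The chart is $1$--non--degenerate if $b$ is on a wall, or if $b$ is regular
and $dT(b)\ne0$.

\noindent{\rm(iv)} Let $H$, $\Omega$ and the area form be real analytic. Suppose that, for each page, the
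space $\Lambda:=\{k\in\R^{n+1}:k\cdot\omega\equiv0\}$ satisfies $\dist(k,\Lambda)\ge c|k|^{-\nu_0}$ for all
$k\in\Z^{n+1}\setminus\{0\}$. Then the chart is $\alpha$--non--degenerate for some $\alpha>0$.
\end{proposition}

\begin{remark}
The averaged system and the fluxes do not depend on $\Omega$. Hence (i) gives the rate $\sqrt\e$ for
quasi--periodic forcing with almost every frequency vector, with no twist condition on $H$. At regular
points the condition in (ii) follows from Kolmogorov's condition, and also from the iso--energetic one.
R\"ussmann's condition is the case $\Lambda=\{0\}$ of (iv).
\end{remark}

We use the following form of Pyartli's lemma \cite{Py}, proved in Appendix~\ref{appB}.

\begin{lemma}\label{sublevel}
Let $r\ge1$ and let $\varphi$ be a function on a box, with $\|\varphi\|_{C^{r+1}}\le A$ and
$\max_{|\beta|\le r}|\partial^\beta\varphi|\ge a>0$ at every point. Then
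$\meas\{|\varphi|<\delta\}\le C(A/a)(\delta/a)^{1/r}$, where $C$ depends only on $r$ and on the side lengths
of the box.
\end{lemma}

\noindent{\bf Proof of Proposition~\ref{criteria}.} We work on one page and write $k=(k_0,\hat k)$.

\smallskip\noindent(i) If $\hat k=0$, then $|k\cdot\omega|\gtrsim1/\ell$. The set in \eqref{ND} is then empty
unless $\delta|\log\eta|\gtrsim1$, and its measure is $\lesssim\eta|\log\eta|\,\delta$.

If $\hat k\ne0$, let $\mathfrak m_k$ be the image under $k\cdot\omega$ of the finite measure
$|h|^{-3/4}dh\,dz$ (of $dh\,dz$, in a regular chart), and let
$\mathfrak m_k^*(v):=\sup_{\delta>0}\mathfrak m_k((v-\delta,v+\delta))/\delta$. The translation adds
$\hat k\cdot\Omega_0$ to $k\cdot\omega$. Hence the measure in \eqref{ND} is at most
$\eta^{3/4}\delta\,\mathfrak m^*_k(-\hat k\cdot\Omega_0)$. By the Hardy--Littlewood maximal inequality
$\mathfrak m_k^*$ is finite almost everywhere, and the points $\Omega_0$ of a given ball with
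$\mathfrak m_k^*(-\hat k\cdot\Omega_0)>|k|^{n+2}$ have measure $\lesssim|k|^{-n-2}$. This is summable over
$\Z^{n+1}\setminus\{0\}$, and the Borel--Cantelli lemma gives \eqref{ND} with $\nu=n+2$.

\smallskip
For the other statements consider
\[
\varphi_k:=T\,k\cdot\omega=2\pi k_0+\hat k\cdot\oint\Omega\,dt\,.
\]
In a regular chart we use the variables $(h,z)$. Near a wall we use $(\xi,z)$, with $\xi=\log|h|$. Each
layer is then a box of fixed size, on which $|dh|\le\eta\,|d\xi|$ and every derivative of $\varphi_k$ is
$\lesssim|k|\ell$. Moreover $|k\cdot\omega|<\delta$ implies $|\varphi_k|\lesssim\ell\delta$.

\smallskip\noindent(ii), (iii) It suffices to show that, for some $\nu_0$,
\begin{equation}\label{transversal}
|\varphi_k|+|d\varphi_k|\gtrsim|k|^{-\nu_0}\,,\qquad k\in\Z^{n+1}\setminus\{0\}\,.
\end{equation}
Indeed, Lemma~\ref{sublevel} with $r=1$ then bounds the measure in \eqref{ND} by
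$C|k|^{1+2\nu_0}\eta|\log\eta|^2\delta$. If $\hat k=0$, then $|\varphi_k|\ge2\pi$; so let $\hat k\ne0$.

In case (ii), at a regular point, the rank condition gives $|\varphi_k|+|d\varphi_k|\gtrsim|k|$. At a wall
point it gives $|\hat k\cdot a_\Omega|+|\partial_z(\hat k\cdot a_\Omega)|\gtrsim|\hat k|$, while by
\eqref{expansion}, as $h\to0$,
\[
\partial_\xi\varphi_k=-\hat k\cdot a_\Omega+o(|\hat k|)\,,\qquad
\partial_z\varphi_k=-\xi\,\partial_z(\hat k\cdot a_\Omega)+O(|\hat k|)\,.
\]
Since $|\xi|\to\infty$, we get $|d\varphi_k|\gtrsim|\hat k|$ for $h_0$ small. In case (iii),
$d\varphi_k=(\hat k\cdot\Omega)\,dT$, and near a wall $\partial_\xi T\to-a_1<0$. Thus \eqref{transversal}
holds in all cases.

\smallskip\noindent(iv) The function $\varphi_k$ depends linearly on the projection of $k$ on
$\Lambda^\perp$, and for integer $k\ne0$ this projection has length at least $c|k|^{-\nu_0}$. Hence it is
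enough to prove \eqref{ND} uniformly for unit vectors $k\in\Lambda^\perp$. At a regular point the Taylor
series of $\varphi_k$ is not zero. As $\Lambda^\perp$ has finite dimension, the map sending $k$ to the
$r$--jet of $\varphi_k$ is injective for some $r$, and Lemma~\ref{sublevel} gives $\alpha=1/r$.

Near a wall point $z_0$, Proposition~\ref{logs} gives $\varphi_k=\sum_{j\ge0}(A_j(z)\xi+B_j(z))h^j$, with
coefficients analytic in $z$ and linear in $k$. By the same argument there is $N$ such that
\[
\max_{j,|\beta|\le N}\big(|\partial_z^\beta A_j|+|\partial_z^\beta B_j|\big)\gtrsim1\qquad
\text{for $z$ near $z_0$}\,.
\]
The functions $e^{j\xi}$ and $\xi e^{j\xi}$, $0\le j\le N$, form a fundamental system of a differential
equation with constant coefficients of order $2N+2$. Translating $\xi$ to the origin, we see that any sum
$\mathcal P=\sum_{j\le N}(A_j\xi+B_j)h^j$ satisfies
\[
\max_{i\le2N+1}|\partial_\xi^i\mathcal P|\asymp\max_{j\le N}|h|^j\big(|A_j|+|A_j\xi+B_j|\big)
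\gtrsim\frac{|h|^N}\ell\max_{j\le N}\big(|A_j|+|B_j|\big)\,.
\]
Apply this to the truncations of $\partial_z^\beta\varphi_k$, whose remainders are $O(|h|^{N+1}\ell)$ with
all their derivatives. For $h_0$ small and $r:=3N+1$ we get
$\max_{|\beta|\le r}|\partial^\beta\varphi_k|\ge\eta^{N+1}$ on the layer, the derivatives being taken in
$(\xi,z)$. By Lemma~\ref{sublevel} there is $N'\ge1$ such that the measure in \eqref{ND} is
\[
\lesssim\eta\min\{1,\eta^{-N'}\delta^{1/r}\}\le\eta\,(\eta^{-N'}\delta^{1/r})^{1/(4N')}
=\eta^{3/4}\delta^{1/(4N'r)}\,.
\]
This is \eqref{ND} with $\alpha=1/(4N'r)$. \qed

\medskip
The lower bound comes from the familiar mechanism of trapping in a resonance.

\begin{proposition}\label{optimal}
There is a system satisfying Assumptions~\ref{ass1} and~\ref{ass2}, with $\alpha=1$, for which the mean
error in \eqref{main1} and the error in a probability of capture are both at least $c\sqrt\e$, for some
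$c>0$ and all small $\e$.
\end{proposition}

\begin{proof}
Take $n=m=1$, $H=p^2/2-q^2/2+q^4/4$, remove the two centres, and consider
\[
\dot q=p\,,\qquad\dot p=q-q^3-\e z^2p\,,\qquad\dot z=\e(1-2\sin\lambda)\,,\qquad\dot\lambda=z\,,
\]
with $f$ cut off outside a sufficiently large compact set. Here $\omega=(2\pi/T(h),z)$ and $\Omega_*=z$, so
that $\alpha=1$ by Proposition~\ref{criteria}--(ii). If $I$ is the area enclosed by a level curve, the
averaged system is $dz/ds=1$, $dI/ds=-z^2I$. Let $K=\{1\le h\le2,\ |z|\le r_1\}$. For $r_1$ small and $S$
large, every averaged trajectory issuing from $K$ crosses the figure eight before time $S$, at a value of
$z$ bounded away from zero. The flux into each loop is $z^2$ times its area. Hence both assumptions hold,
and $Y_S$ lies in each loop with probability $1/2$.

The perturbed system conserves $z^2/(2\e)-\lambda-2\cos\lambda$, with $\lambda$ lifted to $\R$, and the
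function $-\lambda-2\cos\lambda$ has a strict local minimum at $\pi/6$. Thus the initial data with
$|z|\le c\sqrt\e$ and $|\lambda-\pi/6|\le c$ keep $|z|\lesssim\sqrt\e$. For them $|\dot H|\lesssim\e^2$, so that
$H\ge1/2$ up to the time $S/\e$. These data form a subset of $\pi^{-1}(K)$ of measure $\gtrsim\sqrt\e$, on
which $e_\e\gtrsim1$ and no capture occurs. If $\rho$ is positive at some point with $z=0$ and
$\lambda=\pi/6$, the two probabilities of capture add up to at most $1-c\sqrt\e$.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{logs}}\label{appA}

By the Morse lemma with parameters, near each saddle there are coordinates $(v_1,v_2,z)$, analytic if $H$
is, in which $H=v_1v_2$. Along level curves $|dt|=\gamma\,|dv_1/v_1|$, where $\gamma(v_1,v_2,z)>0$ is the
density of the area form. Fix small boxes $|v_1|,|v_2|\le r_0$. For $h$ small, a level curve of a given
page consists of a fixed sequence of passages through boxes and of arcs outside them. The integral over an
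arc is smooth (respectively, analytic) up to $h=0$. A passage, say in the quadrant $v_1,v_2>0$, contributes
\[
J(h,z)=\int_{h/r_0}^{r_0}F(v,h/v,z)\,\frac{dv}v\,,\qquad F:=G\gamma\,.
\]
Write $F=F_0(z)+v_1F_1(v_1,z)+v_2F_2(v_2,z)+v_1v_2F_3(v_1,v_2,z)$, with $F_i$ smooth. Then
\[
J=F_0\log\frac{r_0^2}h+\int_{h/r_0}^{r_0}(F_1+F_2)(v,z)\,dv
+h\int_{h/r_0}^{r_0}F_3(v,h/v,z)\,\frac{dv}v\,.
\]
The second term is smooth up to $h=0$. The last integral is $O(\ell)$. Applying $h\partial_h$ or
$\partial_z$ to it gives a smooth function plus an integral of the same kind, so it is a symbol. This proves
\eqref{expansion} for each piece of the curve, with $a_G=\sum F_0$, the sum running over the passages. If
$F_0=0$, then $J$ tends to $\int_0^{r_0}(F_1+F_2)\,dv$, which is the integral of $G\,dt$ along the two
half--axes.

In the analytic case take $r_0$ so small that $F=\sum F_{ij}(z)v_1^iv_2^j$ converges for
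$|v_1|,|v_2|\le2r_0$ and $z$ in a complex neighborhood of $Z$. Then
\[
J=\log\frac{r_0^2}h\,\sum_iF_{ii}h^i+\sum_{i\ne j}F_{ij}\,\frac{r_0^{i-j}h^j-r_0^{j-i}h^i}{i-j}\,,
\]
and both series converge for complex $|h|\le r_0^2$. \qed

\section{Two elementary lemmata}\label{appB}

\subsection{Proof of Lemma~\ref{sobolev}}
In suitable local coordinates the union of the singular leaves is $\{h=0\}$ or $\{v_1v_2=0\}$. Almost every
line parallel to a coordinate axis meets it in at most one point. On such a line the function is
continuous and locally Lipschitz off that point; since powers of $\ell$ are integrable, its derivative is
integrable on almost every line. The function is therefore absolutely continuous on almost all lines, and
belongs to $W^{1,1}$. Mollification gives the approximating sequence $G_i$. By \eqref{jac},
$\int_0^S|V(G_i-G)|(\phi^sx)\,ds\to0$ in $L^1(\mu)$, hence almost everywhere along a subsequence. The formula
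for $G$ follows from the one for $G_i$. \qed

\subsection{Proof of Lemma~\ref{sublevel}}
Since $A\ge a$, we may assume $\delta<a$. Let $N$ be the dimension, and divide the box into $O((A/a)^N)$ boxes
of diameter at most $ca/A$. If one of them meets $\{|\varphi|<\delta\}$, then at some point of it a partial
derivative of order $j$, with $1\le j\le r$, is at least $a$ in modulus. Hence there is a unit vector $e$ with
$|\partial_e^j\varphi|\gtrsim a$ at that point and, if $c$ is small, on the whole small box.

Suppose that a line parallel to $e$ meets $\{|\varphi|<\delta\}$, inside this box, in a set of length $l$. This
set contains $j+1$ points at mutual distances $\gtrsim l$. Their divided difference gives
$a\lesssim\delta/l^j$, so that $l\lesssim(\delta/a)^{1/r}$. By Fubini's theorem each small box contributes
$\lesssim(a/A)^{N-1}(\delta/a)^{1/r}$, and the claim follows by summation. \qed

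\end{document}
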